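\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsmath,amsfonts,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\Sch}{\mathcal S}
\newcommand{\Tr}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\un}{\mathbf 1}
\newcommand{\hp}{\hat\phi}
\newcommand{\Ks}{K^{\mathrm{sym}}}
\newcommand{\Jd}{J^{\mathrm{dir}}}
\newcommand{\Jx}{J^{\mathrm{ex}}}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\Div}{Div}

\title[The Boltzmann--Fermi--Dirac equation without cut-off]{Global smooth solutions of the Boltzmann--Fermi--Dirac equation without cut-off}
\author{Claude}
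\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the inhomogeneous Boltzmann--Fermi--Dirac equation in three dimensions, with the weak coupling kernel of a smooth long range potential. We prove that every smooth, periodic, rapidly decaying initial datum with values in $[0,1]$ gives rise to a unique global smooth solution. The angular singularity can have any order $2s\in(0,2)$, and the datum can contain vacuum and saturated regions. The main step is a De Giorgi lemma, with polynomial constants, which needs no lower bound on the mass density.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The purpose of this article is to prove global regularity, for data of any size, for an inhomogeneous Boltzmann equation without cut-off. The equation is the one for weakly coupled fermions. Our tool is the De Giorgi theory for kinetic integro-differential equations that Imbert and Silvestre \cite{IS} built for the classical Boltzmann equation.

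The Boltzmann--Fermi--Dirac (or Uehling--Uhlenbeck \cite{UU}) equation reads
\begin{equation}\label{e:bfd}
f_t+v\cdot\nabla_xf=Q(f)\qquad\text{for } t>0,\ x\in\T^3,\ v\in\R^3 .
\end{equation}
The unknown obeys the Pauli exclusion principle $0\le f\le1$, and
\[
Q(f)=\int_{\R^3}\int_{\Sp}\Gamma\,B\dd\sigma\dd v_*,\qquad
\Gamma=f'f'_*(1-f)(1-f_*)-ff_*(1-f')(1-f'_*).
\]
Here $f,f_*,f',f'_*$ are the values of $f(t,x,\cdot)$ at $v$, $v_*$ and
\[
v'=\frac{v+v_*}2+\frac{|v-v_*|}2\sigma,\qquad v'_*=\frac{v+v_*}2-\frac{|v-v_*|}2\sigma .
\]
The weak coupling limit of the Schr\"odinger equation leads formally \cite{ESY,BCEP} to the kernel
\begin{equation}\label{e:B}
B=\frac{|v-v_*|}8\Big(\hp(v'-v)^2+\hp(v'_*-v)^2-2\vartheta\,\hp(v'-v)\hp(v'_*-v)\Big),
\end{equation}
where $\hp$ is the Fourier transform of the interaction potential. Spinless particles correspond to $\vartheta=1$, and we allow any $\vartheta\in[0,1]$. Throughout the paper $\hp$ is real and radial, and for some $s\in(0,1)$ and $\lambda\in(0,1]$,
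\begin{equation}\label{e:phi}
|\hp(h)|\ge\lambda|h|^{-1-s}\ \text{ for } |h|\le\lambda,\qquad
|\hp(h)|\le\Lambda_n|h|^{-1-s}\jb h^{-n}\ \text{ for all } h \text{ and all } n\ge0 .
\end{equation}
We write $\jb h=(1+|h|^2)^{1/2}$. The model case is the potential $\phi(x)=\jb x^{-p}$ with $1<p<2$, for which $s=2-p$. As the deviation angle $\theta$ tends to zero, $B$ is comparable to $|v-v_*|^{-1-2s}\theta^{-2-2s}$. Thus $B$ is not integrable on the sphere, and $Q(f)$ is the limit of the integrals over $\{|v'-v|>\eps,\ |v'_*-v|>\eps\}$.

The regularity theory of the classical equation \cite{Sil16,IS,ISglobal} assumes upper bounds on the mass and energy densities
\[
\rho(t,x)=\int f\dd v,\qquad E(t,x)=\int f|v|^2\dd v,
\]
and on the entropy density. Without such an assumption, global regularity for large data is a well known open problem \cite[Section 3]{Sil22}. The Pauli bound does not control $\rho$ or $E$, since $f$ could fill larger and larger sets of velocities near one point. We show that this does not happen for \eqref{e:bfd}, and that no other singularity forms.

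Let $\Sch$ be the space of smooth functions on $\T^3\times\R^3$ that decay, with all their derivatives, faster than any power of $|v|$. A \emph{smooth solution} on an interval $I$ is a solution $f\in C^1(I;\Sch)$ with $0\le f\le1$.

\begin{thm}[Global regularity]\label{t:main}
Assume \eqref{e:B} and \eqref{e:phi} with $s\in(0,1)$. For every $f_0\in\Sch$ with $0\le f_0\le1$, the equation \eqref{e:bfd} has a unique smooth solution on $[0,\infty)$ with $f(0)=f_0$. It belongs to $C^\infty([0,\infty);\Sch)$.
\end{thm}

The bounds on $\rho$ and $E$ come from the next estimate. It involves no derivative of $f_0$ and no lower bound.

\begin{thm}[Pointwise decay]\label{t:decay}
Let $f$ be a smooth solution on $[0,T]$ with $f(0)=f_0\le1-\delta_0$ for some $\delta_0>0$. For each $m\ge4$ there is an $m'$, depending on $m$ and $s$, such that
\[
f(t,x,v)\le C\jb v^{-m}\qquad\text{in }[0,T]\times\T^3\times\R^3 .
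\]
The constant $C$ depends only on $\phi$, $m$, $\delta_0$, $\sup\jb v^{m'}f_0$ and an upper bound for $T$.
\end{thm}

\begin{remark}
Our proofs use the decay of $\hp$ at infinity, which expresses the smoothness of $\phi$. They do not cover potentials that are singular at the origin, nor product kernels $|v-v_*|^\gamma b(\cos\theta)$. The estimates are not uniform as $t\to\infty$.
\end{remark}

\subsection{A kinetic integro-differential equation with exclusion}

The central idea of \cite{IS} is to read the collision operator as an integro-differential operator in $v$ with a rough kernel. The kernel need not be symmetric, provided its anti-symmetric part has enough cancellation, and De Giorgi's method then applies. In our case, \eqref{e:bfd} takes the form
\begin{equation}\label{e:ide}
f_t+v\cdot\nabla_xf=PV\int_{\R^3}\Big(K(v,v')f'(1-f)-K(v',v)f(1-f')\Big)\dd v' ,
\end{equation}
where $K\ge0$ is an integral of $f'_*(1-f_*)$ over a plane. The difference $K(v,v')-K(v',v)$ is linear in $f$, and it has the two cancellation properties found in \cite[Lemmas 3.6 and 3.7]{IS}. This yields energy estimates for all truncations of $f$, in spite of the exclusion factors.

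\subsection{The main estimate}

Theorem \ref{t:decay}, and the lower bound needed for Theorem \ref{t:main}, are both deduced from the following result.

\begin{thm}[De Giorgi lemma allowing vacuum]\label{t:dg}
Let $f$ be a smooth solution on $I=[t_0,t_1]$, with $t_1-t_0\le T$. Assume that $f\le1-\delta$ and $f\le N\jb v^{-4}$, where $\delta>0$ and $N\ge2$. For $v_0\in\R^3$, let $\mathcal Q_r=I\times\T^3\times B_r(v_0)$. There are $\beta_0>0$, depending on $s$, and $c>0$, depending on $\phi$, $\delta$ and $T$, such that the following holds for all $\ell\in(0,1]$.
\begin{enumerate}
\item[(i)] If $\ell\ge1/N$, $f(t_0)\le\ell/2$ in $\T^3\times B_2(v_0)$ and $|\{f>\ell/2\}\cap\mathcal Q_2|\le cN^{-\beta_0}$, then $f\le\ell$ in $\mathcal Q_1$.
\item[(ii)] If $f(t_0)\ge\ell$ in $\T^3\times B_2(v_0)$ and $|\{f<\ell\}\cap\mathcal Q_2|\le cN^{-\beta_0}$, then $f\ge\ell/2$ in $\mathcal Q_1$.
\end{enumerate}
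\end{thm}

The constants are independent of $v_0$ and $\ell$, and the dependence on $N$ is polynomial.

\subsection{Comments on the results and related works}

\subsubsection{Difficulties of the problem}

The kernel of the classical equation is even in $v'-v$, which makes it possible to obtain upper bounds from the maximum principle \cite{Sil16,GHS}. The factor $1-f_*$ destroys this symmetry. It creates a term in divergence form whose coefficient is as rough as $f$. For this reason we begin with weighted $L^2$ norms, which turn out to grow at most exponentially (Proposition \ref{p:moments}). Theorem \ref{t:dg} converts them into pointwise bounds. Its constants depend on the quantity that we want to estimate, but only through a fixed power, and we have moments of every order to absorb it.

The De Giorgi lemma of \cite[Section 6]{IS} needs a coercive kernel, and hence a lower bound on $\rho$. We cannot prove a lower bound before the upper bounds are known. Instead, we use that the error terms of the energy estimate are small wherever the dissipation is weak. In \cite{IS} the gain of integrability comes from the fractional Kolmogorov equation. Here it comes from Serre's compensated integrability \cite{Serre}, which needs no regularity in $v$. That inequality was combined with a De Giorgi iteration, for scalar conservation laws, by Serre and Silvestre \cite{SS}.

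Finally, when \eqref{e:ide} is written as a linear equation, the kernel depends on the value $f(v)$, and we cannot verify the cancellation hypotheses of \cite{IS} for it. We apply their H\"older estimate to the symmetric part only. The rest is of lower order because the Radon transform is smoothing, and we absorb it with a Schauder estimate.

\subsubsection{Kinetic equations for fermions}

Dolbeault \cite{Dol} proved global existence and uniqueness when $B$ is integrable on $\R^3\times\Sp$. In that case the Pauli bound makes $Q$ bounded. Weak solutions were constructed by Lions \cite{Lions} for locally integrable kernels, and by Alexandre \cite{Ale} and Lu \cite{Lu} without cut-off. Their regularity and uniqueness are not addressed there. With cut-off, there are global strong solutions near equilibrium or vacuum \cite{OW}, under a smallness condition that allows large amplitudes \cite{Li}, and in a slab \cite{AN}. The space homogeneous equation with the weak coupling kernel is studied in \cite{HLP}.

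The closest result is that of Golding and Henderson \cite{GH}. They construct global classical solutions, for large rough data, of the inhomogeneous Landau--Fermi--Dirac equation with Coulomb potential. That second order equation is the formal grazing limit of \eqref{e:bfd}. The insight that the Pauli bound prevents the loss of decay in $v$ at this scaling is theirs; see also \cite{GHS}. We do not know of a result in the literature that gives global regularity for large data for a Boltzmann collision operator without cut-off in three space dimensions.

\subsubsection{Regularity theory for kinetic integro-differential equations}

Schauder estimates for kinetic integral equations were proved in \cite{ISschauder}. We include a short proof of the version that we need, in order to follow its dependence on $|v|$. The change of variables for large velocities comes from \cite{IS,ISglobal}. The filling of vacuum for the classical equation is due to Henderson, Snelson and Tarfulea \cite{HST}, and \cite{GH} treats saturation in the Landau case. We only need a qualitative form of these facts. The short time existence proof adapts Oleinik's version of Bernstein's method for degenerate equations \cite{OR}.

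\subsection{Organization of the article}

Section \ref{s:prelim} contains the notation, the two theorems that we quote, and an estimate for frozen kernels. The kernel $K$ is studied in Section \ref{s:kernel} and the energy estimates in Section \ref{s:energy}. Theorems \ref{t:dg} and \ref{t:decay} are proved in Section \ref{s:dg}. Lower bounds and regularity estimates follow in Sections \ref{s:lower} and \ref{s:reg}, and Theorem \ref{t:main} is proved in Section \ref{s:proof}. Short time existence is deferred to Appendix \ref{s:local}.

\section{Preliminaries}\label{s:prelim}

\subsection{Notation}

Functions on $\T^3=\R^3/\mathbb Z^3$ are identified with periodic functions. We write $z=(x,v)$, $\Tr=\partial_t+v\cdot\nabla_x$, $h=v'-v$ and $e=h/|h|$. A kernel $k(t,x,v,v')$ is also viewed as a function of $(t,z,h)$, and
\[
L_kg=PV\int(g'-g)\,k\dd h .
\]
We set $\|g\|_m=\sup_z\jb v^m|g|$ and $\|g\|_{n,m}=\sum_{|\mathsf a|\le n}\|\partial_z^{\mathsf a}g\|_m$. The notation $X\lesssim Y$ means $X\le CY$, where $C$ may depend on $\phi$ and on the exponents in use. Any further dependence is specified in each section.

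For $y=(y_x,y_v)\in\R^6$, let $|y|_*=|y_x|^{1/(1+2s)}+|y_v|$ and
\[
\delta_yg(z)=g(z+y)-g(z),\qquad\delta^2_yg(z)=g(z+y)+g(z-y)-2g(z).
\]
We write $\delta_h$ and $\delta_h^2$ when $y=(0,h)$. For $\mu\in(0,2)\setminus\{1\}$, we define
\[
|g|_\mu=\|g\|_4+\sup_{0<|y|_*\le1}|y|_*^{-\mu}\|\delta^2_yg\|_4 .
\]
Iterating the identity $\delta_yg(z)=\frac12\delta_{2y}g(z)-\frac12\delta^2_yg(z+y)$, and using $|2y|_*\le2|y|_*$, gives
\begin{equation}\label{e:marchaud}
\|\delta_yg\|_4\lesssim|g|_\mu|y|_*^{\min(\mu,1)}\qquad\text{for }|y|_*\le1 .
\end{equation}

\subsection{Two results from the literature}

Given a unit vector $e_0$, let $\mathcal C=\{h:|h\cdot e_0|\le|h|/\sqrt2\}$.

\begin{thm}[H\"older estimate {\cite[Theorem 1.5]{IS}}]\label{t:IS}
Let $k(t,x,v,v')\ge0$ be symmetric in $(v,v')$. Assume that for $v\in B_2$ and all $h$,
\[
\Lambda^{-1}|h|^{-3-2s}\un_{\mathcal C\cap B_{1/\Lambda}}(h)\le k\le\Lambda|h|^{-3-2s}.
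\]
If $\Tr u=L_ku+H$ in $(-1,0]\times B_1\times B_1$, then
\[
\|u\|_{C^{\alpha_0}((-1/2,0]\times B_{1/2}\times B_{1/2})}\le C\big(\|u\|_{L^\infty((-1,0]\times B_1\times\R^3)}+\|H\|_{L^\infty}\big),
\]
where $C$ and $\alpha_0\in(0,1)$ depend only on $s$ and $\Lambda$.
\end{thm}

We use this only for smooth $u$. To see that it is a special case of the theorem in \cite{IS}, add $|h|^{-3-2s}\un_{|h|\ge1/\Lambda}$ to the kernel. This changes $H$ by at most $C\|u\|_{L^\infty}$, and the lower bound then holds in all of $\mathcal C$. The nondegeneracy and upper bound hypotheses are now immediate. The cancellation hypotheses hold by symmetry. Coercivity follows from Plancherel's theorem, because $\int_{\mathcal C}(1-\cos h\cdot\xi)|h|^{-3-2s}\dd h\gtrsim|\xi|^{2s}$.

\begin{thm}[Compensated integrability \cite{Serre}]\label{t:serre}
Let $\mathcal A$ be a compactly supported, integrable field of symmetric positive semi-definite $4\times4$ matrices on $\R^4$. If its row-wise divergence is a finite measure, of total variation $\|\Div\mathcal A\|$, then
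\[
\int_{\R^4}(\det\mathcal A)^{1/3}\le C\|\Div\mathcal A\|^{4/3},
\]
with an absolute constant $C$.
\end{thm}

\subsection{A change of variables}

For $v_0\in\R^3$, let $M=(\mathrm{Id}+v_0\otimes v_0)^{1/2}$, and take $e_0$ parallel to $v_0$ in the definition of $\mathcal C$. Then
\begin{equation}\label{e:M}
|Mh|=|h|\jb{v_0\cdot e},\qquad\det M=\|M\|=\jb{v_0},\qquad Mh\in\mathcal C\ \Rightarrow\ |v_0\cdot e|\le1 .
\end{equation}
For $\tau>0$ we write
\[
r_\tau=\tau^{1/2s},\qquad\tilde r_\tau=(\tau/\jb{v_0})^{1/2s},\qquad q=1+\frac1{2s},
\]
so that $\|M\|/\tilde r_\tau=\jb{v_0}^q/r_\tau$.

\subsection{Kolmogorov equations with a frozen kernel}

\begin{prop}[Pointwise Schauder estimate]\label{p:schauder}
Let $0<t_0\le T$, $z_0=(x_0,v_0)$ and $z(t)=(x_0+(t-t_0)v_0,v_0)$. Let $k(t,h)$ be even in $h$, with
\[
\Lambda^{-1}|h|^{-3-2s}\un_{\{|h|\le1/\Lambda,\ |v_0\cdot e|\le1\}}\le k(t,h)\le\Lambda|h|^{-3-2s}.
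\]
Let $g\in C^1([0,t_0];\Sch)$ and $0<\alpha<\min(2s,2-2s)$. Assume that $R=\Tr g-L_kg$ satisfies $|\delta_yR(t,z(t))|\le A|y|_*^\alpha$ for all $t$ and $y$. Then, for $|y|_*\le1$,
\[
|\delta^2_yg(t_0,z_0)|\le C\big(A\jb{v_0}^{2q}+\|g(0)\|_{2,0}\big)|y|_*^{2s+\alpha},
\]
where $C$ depends on $s$, $\alpha$, $\Lambda$ and $T$.
\end{prop}

\begin{proof}
Let $\xi_\tau$ be the symmetric pure jump process with independent increments, $\xi_0=0$, and jump intensity $k(t_0-\tau,h)\dd h\dd\tau$. Let $\zeta_\tau=\int_0^\tau\xi$. Duhamel's formula reads
\[
g(t_0,x,v)=\mathbb E\,g(0,x-t_0v-\zeta_{t_0},v+\xi_{t_0})+\int_0^{t_0}\mathbb E\,R(t_0-\tau,x-\tau v-\zeta_\tau,v+\xi_\tau)\dd\tau .
\]
We apply $\delta_y^2$ at $z_0$. The first term contributes at most $C\|g(0)\|_{2,0}|y|_*^2$. The second contributes $\int_0^{t_0}\mathbb E\,\delta^2_{\tilde y}R_\tau(Z)\dd\tau$, where
\[
Z=\Big(\frac{-\zeta_\tau}{\tau r_\tau},\frac{\xi_\tau}{r_\tau}\Big),\qquad
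\tilde y=\Big(\frac{y_x-\tau y_v}{\tau r_\tau},\frac{y_v}{r_\tau}\Big),\qquad
R_\tau(X,V)=\delta_{(\tau r_\tau X,\,r_\tau V)}R(t_0-\tau,z(t_0-\tau)).
\]
By hypothesis, $|R_\tau(\cdot)|\le Ar_\tau^\alpha|\cdot|_*^\alpha$.

We treat the jumps smaller than $r_\tau$ by Doob's $L^2$ inequality, and the others by the subadditivity of $|\cdot|^\alpha$. This gives $\mathbb E\sup_{[0,\tau]}|\xi|^\alpha\le Cr_\tau^\alpha$, and so $\mathbb E|Z|_*^\alpha\le C$. Only the evenness and the upper bound of $k$ were used here. If $r_\tau\le|y|_*$, then $|\tilde y|_*\le2|y|_*/r_\tau$, and therefore
\begin{equation}\label{e:sch1}
|\mathbb E\,\delta^2_{\tilde y}R_\tau(Z)|\le CA|y|_*^\alpha .
\end{equation}

Now fix $\tau$ with $r_\tau\ge|y|_*$, so that $|\tilde y|\le C|y|_*/r_\tau$. By \eqref{e:M}, for a small $c=c(s,\Lambda,T)$,
\[
k\ge k^1:=\Lambda^{-1}|Mh|^{-3-2s}\un_{\mathcal C\cap B_{c\tilde r_\tau}}(Mh).
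\]
Splitting the intensity as $k^1+(k-k^1)$, we write $Z=Z^1+Z^2$ with independent terms and $\mathbb E|Z^2|_*^\alpha\le C$. We substitute $h=\tilde r_\tau M^{-1}\tilde h$. This shows that $Z^1$ is obtained by applying $(\tilde r_\tau/r_\tau)M^{-1}$ to both components of a random vector whose characteristic function is
\[
(a,b)\mapsto\exp\Big(-\Lambda^{-1}\int_0^1\int_{\mathcal C\cap B_c}\big(1-\cos\tilde h\cdot(b-\theta a)\big)|\tilde h|^{-3-2s}\dd\tilde h\dd\theta\Big).
\]
The double integral is smooth, has polynomially bounded derivatives, and is at least $c'|(a,b)|^{2s}-C$. So this is a Schwartz function, which depends on $v_0$ only through a rotation. Hence $Z^1$ has a density $\psi$ with $\int|D^2\psi|(1+|\cdot|)\le C\jb{v_0}^{2q}$. Moving the second difference onto $\psi$, we get
\begin{equation}\label{e:sch2}
|\mathbb E\,\delta^2_{\tilde y}R_\tau(Z)|\le CA\jb{v_0}^{2q}|y|_*^2\,r_\tau^{\alpha-2}.
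\end{equation}
Since $2-\alpha>2s$, integrating \eqref{e:sch1} and \eqref{e:sch2} in $\tau$ gives the result.
\end{proof}

\section{The Fermi--Dirac kernel}\label{s:kernel}

In this section $t$ and $x$ are fixed, and $f$ is a Schwartz function of $v$ with values in $[0,1]$.

\subsection{The collision operator in integro-differential form}

We use Carleman's variables $v'=v+h$, $v'_*=v+w$, $v_*=v+h+w$, with $w\perp h$. In them, $|v-v_*|\dd\sigma\dd v_*=4|h|^{-1}\dd w\dd h$, see \cite[Lemma A.1]{Sil16}. Both this measure and $\Gamma$ are unchanged when $h$ and $w$ are swapped. Therefore
\begin{equation}\label{e:carleman}
Q(f)=PV\int\frac1{|h|}\int_{w\perp h}W\,\Gamma\dd w\dd h,\qquad
W=\hp(h)^2\Big(1-\frac{2\vartheta\hp(h)\hp(w)}{\hp(h)^2+\hp(w)^2}\Big),
\end{equation}
with $W=0$ if $\hp(h)=0$. The principal value is needed in $h$ only, because the region $|w|\le\eps<|h|$ contributes $O(\eps^{2-2s})$. The function $W$ depends only on $|h|$ and $|w|$, and
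\begin{equation}\label{e:W}
0\le W\le2\hp(h)^2,\qquad|W-\hp(h)^2|\le2|\hp(h)\hp(w)| .
\end{equation}
Let $\kappa(h)=\hp(h)^2/|h|$ and $\kappa_1(h)=|\hp(h)|/|h|$. Both decay rapidly. The first is comparable to $|h|^{-3-2s}$ in $B_\lambda$, and the second is integrable. Since $\hp$ is integrable on planes through the origin,
\begin{equation}\label{e:exch}
\frac1{|h|}\int_{w\perp h}|W-\hp(h)^2|\dd w\lesssim\kappa_1(h).
\end{equation}

The formula \eqref{e:carleman} is \eqref{e:ide} with
\[
K(v,v')=\frac1{|h|}\int_{w\perp h}Wf'_*(1-f_*)\dd w .
\]
We define
\[
\Ks=\frac{K(v,v')+K(v',v)}2,\qquad J=K(v,v')-K(v',v)=\frac1{|h|}\int_{w\perp h}W(f'_*-f_*)\dd w .
\]
Note that $|J|\le2\Ks$. For any numbers $u,u'$,
\begin{equation}\label{e:flux}
K(v,v')u'(1-u)-K(v',v)u(1-u')=\Ks(u'-u)+J\Big(\frac{u+u'}2-uu'\Big).
\end{equation}
The last bracket equals $u(1-u)+(\frac12-u)(u'-u)$. Writing $\Sigma f=PV\int J\dd h$, we obtain
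\begin{equation}\label{e:nondiv}
Q(f)=L_{\bar K}f+f(1-f)\Sigma f,\qquad\bar K=\Ks+\big(\tfrac12-f\big)J=\frac1{|h|}\int_{w\perp h}W\,\Pi\dd w,
\end{equation}
where
\begin{equation}\label{e:Pi}
\Pi=(1-f)f'_*(1-f_*)+ff_*(1-f'_*)=f'_*-f'_*f_*-ff'_*+ff_*\ge0 .
\end{equation}
We also have $\bar K=K_0+K_1$, with
\begin{equation}\label{e:K0}
K_0=\frac1{|h|}\int_{w\perp h}Wf'_*(1-f'_*)\dd w,\qquad K_1=\frac1{|h|}\int_{w\perp h}W(f'_*-f)(f'_*-f_*)\dd w .
\end{equation}
The kernel $K_0$ is even in $h$. Since $f$ is smooth, $K_1=O(|h|\kappa)$.

\subsection{Upper and lower bounds}

Let
\[
Pf(v,h)=\int_{w\perp h}f(v+w)\dd w,\qquad\nu(v)=\int\frac{f(v+u)}{|u|}\dd u .
\]
Since $0\le f\le1$, splitting the integrals at a suitable radius gives
\begin{equation}\label{e:pauli}
\nu\lesssim\rho^{2/3},\qquad\int\frac{f(v+u)}{|u|^2}\dd u\lesssim\nu(v)^{1/2}.
\end{equation}
If $e$ is uniformly distributed on $\Sp$, then $u\cdot e$ is uniformly distributed on $[-|u|,|u|]$. Moreover, the circle $\{e:u\cdot e=r\}$ has center $ru/|u|^2$. This gives, for $r\ge0$, the identities (see also \cite[Lemma A.10]{IS})
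\begin{equation}\label{e:planes}
\begin{aligned}
\int_{\Sp}Pf(v+re,e)\dd e&=2\pi\int_{|u|>r}\frac{f(v+u)}{|u|}\dd u,\\
\int_{\Sp}e\,Pf(v+re,e)\dd e&=2\pi r\int_{|u|>r}\frac{u\,f(v+u)}{|u|^3}\dd u .
\end{aligned}
\end{equation}

\begin{lemma}[Size of the kernel]\label{l:size}
We have $\Ks\le\kappa(h)(Pf(v,h)+Pf(v',h))$ and $K_0\le2\kappa(h)Pf(v,h)$. In particular,
\begin{equation}\label{e:Kup}
\int_{\Sp}\Ks(v,v+re)\dd e\le4\pi\kappa(r)\nu(v).
\end{equation}
If $f\le1-\delta$, then
\begin{equation}\label{e:Klow}
\min(2\Ks,K_0)\ge\delta\big(\kappa(h)Pf(v,h)-C\kappa_1(h)\big).
\end{equation}
\end{lemma}

\begin{proof}
The upper bounds follow from \eqref{e:W} and \eqref{e:planes}. Both $K(v,v')$ and $K_0$ are at least $\delta|h|^{-1}\int Wf'_*\dd w$, so \eqref{e:Klow} follows from \eqref{e:exch}.
\end{proof}

\subsection{The cancellation properties}

We write $J=\Jd+\Jx$, where
\[
\Jd=\kappa(h)\big(Pf(v,h)-Pf(v',h)\big).
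\]
By \eqref{e:exch}, $|\Jx|\lesssim\kappa_1$. Define
\[
b_0(v)=\int_0^\infty\Big|\int_{\Sp}J(v,v+re)\dd e\Big|r^2\dd r,\qquad
b_1(v)=\int_0^\infty\Big|\int_{\Sp}e\,J(v,v+re)\dd e\Big|r^3\dd r .
\]
They bound $|\int\chi J\dd h|$ and $|\int\chi hJ\dd h|$ for any radial function $\chi(h)$ with values in $[0,1]$.

\begin{lemma}[Cancellation]\label{l:cancel}
We have $b_0\lesssim\min(1,\nu^{(1-s)/2})$ and $b_1\lesssim\nu^{(1-s)/2}+\nu^{1/2}$.
\end{lemma}

\begin{proof}
From \eqref{e:planes} and \eqref{e:pauli},
\[
\Big|\int_{\Sp}\Jd\dd e\Big|=2\pi\kappa(r)\int_{|u|<r}\frac{f(v+u)}{|u|}\dd u\lesssim\kappa(r)\min(r^2,\nu),\qquad
\Big|\int_{\Sp}e\Jd\dd e\Big|\lesssim\kappa(r)\,r\,\nu^{1/2}.
\]
So $\Jd$ contributes at most $C\min(1,\nu^{1-s})$ to $b_0$ and $C\nu^{1/2}$ to $b_1$.

Next, $\int(1+|h|)|\Jx|\dd h\lesssim1$. We also have $\int_{\Sp}|\Jx|\dd e\lesssim\kappa(r)\nu$, since $|\Jx|\le2\Ks+|\Jd|$. When $\nu\le1$, we use this for $r>\nu^{1/2}$ and $|\Jx|\lesssim\kappa_1$ for $r\le\nu^{1/2}$. We get $\int(1+|h|)|\Jx|\dd h\lesssim\nu^{1-s}+\nu^{(1-s)/2}$.
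\end{proof}

The kernel $J=J[f]$ is linear in $f$, and the proof did not use smoothness. Separating positive and negative parts, we deduce for any $g$ with $\|g\|_4<\infty$ that
\begin{equation}\label{e:lin}
|\Sigma g|\lesssim\|g\|_0,\qquad\Big|PV\int hJ[g]\dd h\Big|\lesssim\|g\|_4 .
\end{equation}
The operator $\Sigma$ commutes with translations.

\begin{lemma}[The anti-symmetric part is of lower order]\label{l:radon}
For all $v$ and $r$,
\[
\int_{\Sp}|\Jd(v,v+re)|\dd e\lesssim\kappa(r)\,r^{1/2}\|f\|_{L^2(\R^3)}.
\]
\end{lemma}

\begin{proof}
Let $F(e,p)$ be the integral of $f$ over the plane $\{u\cdot e=p\}$. Its Fourier transform in $p$ is the restriction of $\hat f$ to the line $\R e$. Hence $\int_{\Sp}\int_\R|\partial_pF|^2\dd p\dd e=C\|f\|_{L^2}^2$. It remains to note that
\[
|\Jd|=\kappa(r)|F(e,v\cdot e)-F(e,v\cdot e+r)|\le\kappa(r)r^{1/2}\|\partial_pF(e,\cdot)\|_{L^2}.\qedhere
\]
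\end{proof}

\section{Energy estimates}\label{s:energy}

\subsection{An inequality for truncations}

For $r\in(0,\infty]$, let $Q_r(f)$ be the part of the integral in \eqref{e:ide} where $|h|<r$.

\begin{lemma}[Energy inequality]\label{l:energy}
Let $k\in[0,1]$ and $g=(\pm(f-k))_+$. Let $\zeta(v)$ be a $C^2$ function which, together with its derivatives, grows at most polynomially. Set $\Delta=(\zeta'-\zeta)^2+|\zeta'^2-\zeta^2-h\cdot\nabla(\zeta^2)|$. Then, for each $(t,x)$,
\begin{multline*}
\pm\int Q_r(f)\,g\,\zeta^2\dd v+\frac1{12}\iint_{|h|<r}\Ks(g'-g)^2\zeta^2\dd h\dd v\\
\le C\int\Big((kg+g^2)\zeta^2b_0+g^2|\nabla(\zeta^2)|\,b_1+g^2\int_{|h|<r}\Ks\Delta\dd h\Big)\dd v .
\end{multline*}
\end{lemma}

\begin{proof}
All double integrals are over $\eps<|h|<r$, and we let $\eps\to0$ at the end. We treat the sign $+$. The other case follows by replacing $f$, $k$ and $K(v,v')$ with $1-f$, $1-k$ and $K(v',v)$. This preserves $\Ks$ and $k(1-k)$, and changes the sign of $J$.

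Let $\varphi=\zeta^2$, $D=g'-g$, $\bar g=(g+g')/2$ and $\bar\varphi=(\varphi+\varphi')/2$. The left hand side of \eqref{e:flux} is nondecreasing in $u'$ when $u\in[0,1]$. Where $g>0$ we have $f=k+g$ and $f'\le k+g'$. At such points the integrand of $Q_r(f)$ is at most $k(1-k)J+\Phi$, where
\[
\Phi=\Ks D+J\big(\psi(\bar g)+D^2/4\big),\qquad\psi(y)=(1-2k)y-y^2 .
\]
The term $k(1-k)J$ contributes at most $\int kg\varphi b_0$. Since $\Phi$ is anti-symmetric in $(v,v')$,
\[
\iint\Phi\,g\varphi=-\frac12\iint\Phi D\bar\varphi-\frac12\iint\Phi\,\bar g\,(\varphi'-\varphi).
\]
Let $\Psi$ be the primitive of $\psi$ with $\Psi(0)=0$. Then $D\psi(\bar g)=\Psi(g')-\Psi(g)+D^3/12$. Using $|J|\le2\Ks$ and $|D|\le1$, we get
\[
\Phi D\ge\tfrac13\Ks D^2+J\big(\Psi(g')-\Psi(g)\big),\qquad|\Phi\bar g-Jg\psi(g)|\le C\Ks|D|\bar g .
\]
By the anti-symmetry of $J$, it follows that
\begin{multline*}
\iint\Phi\,g\varphi\le-\frac16\iint\Ks D^2\bar\varphi+\iint J\,\Psi(g)\varphi
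+\frac12\iint J\big(\Psi(g)-g\psi(g)\big)(\varphi'-\varphi)\\+C\iint\Ks|D|\,\bar g\,|\varphi'-\varphi| .
\end{multline*}
We have $|\Psi(g)|+|g\psi(g)|\le Cg^2$ and $|\int J(\varphi'-\varphi)\dd h|\le|\nabla\varphi|b_1+2\int\Ks\Delta\dd h$. This bounds the second and third terms. Since $(\varphi'-\varphi)^2\le4\bar\varphi(\zeta'-\zeta)^2$, the last term is at most
\[
\frac1{12}\iint\Ks D^2\bar\varphi+C\iint\Ks g^2(\zeta'-\zeta)^2 .
\]
Finally, $\iint\Ks D^2\bar\varphi=\iint\Ks D^2\varphi$ by symmetry.
\end{proof}

\subsection{Consequences of the Pauli bound}

\begin{prop}[Propagation of weighted norms]\label{p:moments}
Let $f$ be a smooth solution on $[0,T]$ and $n\ge2$. There is a $C$, depending only on $\phi$ and $n$, such that
\[
\iint f(t)^2\jb v^{2n}\dd v\dd x\le e^{Ct}\iint f(0)^2\jb v^{2n}\dd v\dd x .
\]
\end{prop}

\begin{proof}
Let $\mathcal E(t,x)=\int f^2\jb v^{2n}\dd v$. We apply Lemma \ref{l:energy} with $k=0$, $r=\infty$ and $\zeta=\jb v^n$, so that $\Delta\lesssim|h|^2\jb h^{2n}\jb v^{2n-2}$. By \eqref{e:Kup}, Lemma \ref{l:cancel} and \eqref{e:pauli},
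\[
\int Q(f)f\jb v^{2n}\dd v\lesssim\mathcal E+\rho^{2/3}\int f^2\jb v^{2n-2}\dd v .
\]
We claim that the last term is at most $C\mathcal E$. Define $R$ by $|B_R|=\rho/2$, so that $\rho^{2/3}=CR^2$. The claim is clear if $R\le1$. If $R\ge1$, the term is at most $C(\mathcal E+R^{2n+3})$, by splitting the integral at $|v|=R$. Since $f\le1$,
\[
|B_R|\le\int_{|v|>R}f\dd v\lesssim\mathcal E^{1/2}R^{3/2-n}.
\]
Thus $R^{2n+3}\lesssim\mathcal E$, and the claim follows. We conclude by integrating in $x$ and applying Gronwall's lemma.
\end{proof}

\begin{lemma}[Distance to saturation]\label{l:sat}
A smooth solution satisfies $1-\sup f(t)\ge e^{-Ct}(1-\sup f(0))$, with $C$ depending only on $\phi$.
\end{lemma}

\begin{proof}
At a maximum point of $f(t)$ we have $\nabla_xf=0$ and $L_{\bar K}f\le0$. There, \eqref{e:nondiv} and \eqref{e:lin} give $f_t\le C(1-f)$.
\end{proof}

\section{A lemma of De Giorgi allowing vacuum}\label{s:dg}

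\subsection{The iteration}

\begin{proof}[Proof of Theorem \ref{t:dg}]
Let $R_j=1+2^{-j}$. We set
\[
k_j=\ell(1-2^{-j-1}),\quad g_j=(f-k_j)_+\ \text{ in case (i)},\qquad
k_j=\tfrac\ell2(1+2^{-j}),\quad g_j=(k_j-f)_+\ \text{ in case (ii)}.
\]
In both cases $|k_{j+1}-k_j|=2^{-j-2}\ell$, $k_j\le\ell$, $g_j\le N\ell$, and $g_j(t_0)=0$ in $\T^3\times B_2(v_0)$. We measure the strength of the collisions near $v_0$ by
\[
\bar\nu(t,x)=\int f\jb{v-v_0}^{-1}\dd v\lesssim N .
\]
In $B_2(v_0)$ we have $\bar\nu/3\le\nu\lesssim\bar\nu^{2/3}+\bar\nu$. The upper bound follows by applying \eqref{e:pauli} to $f\un_{B_1(v)}$. With $\gamma=(1-s)/3$, Lemma \ref{l:cancel} then gives
\begin{equation}\label{e:small}
\nu+b_0+b_1\lesssim N\bar\nu^\gamma\qquad\text{in }B_2(v_0).
\end{equation}
We define
\[
G_j(t,x)=\{v\in B_{R_j}(v_0):g_j>0\},\qquad a_j=\int_I\int_{\T^3}\bar\nu^\gamma|G_j|\dd x\dd t .
\]
The sets $G_j$ decrease with $j$. By hypothesis $a_0\lesssim cN^{1-\beta_0}$, so we may assume $a_0\le1$. In this proof, $X\preceq Y$ means $X\le C(2^jN)^{C'}Y$, where $C$ depends on $\phi$, $\delta$, $T$ and $C'$ depends on $s$ only.

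\medskip\noindent\emph{Step 1: energy estimates.}
Fix $j$ and let $r=2^{-j-2}$. Take $\zeta_0$ equal to one in $B_{R_{j+1}}(v_0)$, supported in $B_{R_j-r}(v_0)$, with $\|\zeta_0\|_{C^2}\lesssim4^j$. For $i=1,2,3$, let $\zeta_i=\zeta_0\,(3+(v-v_0)_i)^{1/2}$. We set $U=g_j^2/\ell^2$ and
\[
X_i=\int\zeta_i^2\,\Tr U\dd v\quad(0\le i\le3),\qquad
\mathcal D=\ell^{-2}\iint_{|h|<r}\Ks(g_j'-g_j)^2\zeta_0^2\dd h\dd v .
\]
The long jumps are estimated by \eqref{e:Kup}. In case (i), $Q-Q_r\lesssim r^{-2s}\nu\le r^{-2s}\nu N\ell$. In case (ii), $Q_r-Q\lesssim r^{-2s}\nu f\le r^{-2s}\nu\ell$ wherever $g_j>0$. We apply Lemma \ref{l:energy} to $Q_r$. The integrand on its right hand side vanishes outside $G_j$. Using \eqref{e:Kup} and \eqref{e:small}, we get for all $(t,x)$,
\[
X_0+\tfrac16\mathcal D\preceq\bar\nu^\gamma|G_j|,\qquad X_i\preceq\bar\nu^\gamma|G_j| .
\]
These are one-sided bounds. However, $\int_{t_0}^t\int X_i=\iint\zeta_i^2U(t)\ge0$, so the integral of the negative part of $X_i$ is at most that of its positive part. Therefore
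\begin{equation}\label{e:dg1}
\sup_{t\in I}\iint\zeta_0^2U\dd v\dd x+\iint\mathcal D\dd x\dd t+\sum_{i=0}^3\iint|X_i|\dd x\dd t\preceq a_j .
\end{equation}
On $G_{j+1}$ we have $\zeta_0^2U\ge4^{-j-2}$. In particular,
\begin{equation}\label{e:dg2}
\iint|G_{j+1}|\dd x\dd t\preceq a_j .
\end{equation}

\medskip\noindent\emph{Step 2: gain of integrability in $(t,x)$.}
Consider
\[
\mathcal A=\int(1,v-v_0)\otimes(1,v-v_0)\,\zeta_0^2U\dd v
\]
as a function of $t$ and $\tilde x=x-tv_0$. It is periodic in $\tilde x$, and its divergence is
\[
(X_0,\ X_1-3X_0,\ X_2-3X_0,\ X_3-3X_0).
\]
We multiply $\mathcal A$ by $\un_I(t)$ and by a fixed cut-off function of $\tilde x$, equal to one on a period cell. The new terms in the divergence are controlled by the first term in \eqref{e:dg1}. Theorem \ref{t:serre} gives $\iint(\det\mathcal A)^{1/3}\preceq a_j^{4/3}$.

For a bounded set $G\subset\R^3$ with barycenter $\bar v$,
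\[
\det\int_G(1,v-v_0)\otimes(1,v-v_0)\dd v=|G|\det\int_G(v-\bar v)\otimes(v-\bar v)\dd v\gtrsim|G|^6 .
\]
Indeed, a volume preserving linear map makes the last matrix scalar, and $\int_G|v-\bar v|^2\gtrsim|G|^{5/3}$. The determinant is monotone on positive semi-definite matrices. Taking $G=G_{j+1}$, we obtain
\begin{equation}\label{e:dg3}
\iint|G_{j+1}|^2\dd x\dd t\preceq a_j^{4/3}.
\end{equation}

\medskip\noindent\emph{Step 3: the recursion.}
Let $0<\eta\le\lambda r$. We split the integral defining $a_{j+2}$ into three regions.

The region where $\bar\nu\le\eta^s$ contributes $\preceq\eta^{s\gamma}a_j$, by \eqref{e:dg2}.

In the region where $9N|G_{j+1}|>\eta^{3+s}$, we have $|G_{j+2}|\le9N\eta^{-4}|G_{j+1}|^2$. It contributes $\preceq\eta^{-4}a_j^{4/3}$, by \eqref{e:dg3}.

In the remaining region, $\bar\nu>\eta^s$ and $9N|G_{j+1}|\le\eta^{3+s}$. Let $v\in G_{j+2}$ and $\Omega=\{h\in B_\eta:v+h\notin G_{j+1}\}$. For $h\in\Omega$ we have $v+h\in B_{R_{j+1}}(v_0)$, and so $g_j-g_j'\ge2^{-j-3}\ell$. From \eqref{e:planes} and $Pf\le\pi N$,
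\[
\int_\Omega Pf(v,h)\dd h\ge\frac{2\pi}3\nu(v)\eta^3-\pi N|G_{j+1}|\ge\frac\pi9\eta^{3+s}.
\]
Since $\kappa\ge\lambda^2\eta^{-3-2s}$ in $B_\eta$, \eqref{e:Klow} gives $\int_\Omega\Ks\dd h\ge c'\eta^{-s}-C$. Thus $|G_{j+2}|\preceq\eta^s(\mathcal D+|G_{j+1}|)$. This region contributes $\preceq\eta^sa_j$, by \eqref{e:dg1} and \eqref{e:dg2}.

If $a_j>0$, we choose $\eta=\lambda r\,a_j^{1/15}$ and find
\[
a_{j+2}\le C(2^jN)^{C'}a_j^{1+\epsilon},\qquad\epsilon=s\gamma/15 .
\]
This also holds if $a_j=0$. For $C_1$ large, the numbers $y_j=C_1(2^jN)^{C'/\epsilon}a_j$ satisfy $y_{j+2}\le y_j^{1+\epsilon}$. With $\beta_0=1+C'/\epsilon$ and $c$ small, we have $y_0\le1/2$. Then $a_{2j}$ tends to zero faster than any geometric sequence. By \eqref{e:dg2}, $\iint|G_j|\to0$. Since $f$ is continuous, this proves both statements.
\end{proof}

\subsection{Pointwise decay}

\begin{proof}[Proof of Theorem \ref{t:decay}]
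By Lemma \ref{l:sat}, $f\le1-\delta$ with $\delta=e^{-CT}\delta_0$. Let $n=m(\beta_0+3)/2$ and $m'=n+2$. Proposition \ref{p:moments} bounds $\iiint f^2\jb v^{2n}$ by an admissible constant.

Let $N=\sup_{[0,T]}\|f(t)\|_m$, which is finite. We show that if $N$ is larger than some admissible constant, then $\jb{v_0}^mf(t,x,v_0)\le N/2$ at every point. This is a contradiction, and it proves the theorem.

Let $\Theta=2\jb{v_0}^m$. If $\Theta\le N$, the inequality follows from $f\le1$. If $\Theta>N$, let $\ell=N/\Theta\in[1/\Theta,1)$. We have $f_0\le\ell/2$ in $\T^3\times B_2(v_0)$ as soon as $N\ge4\cdot3^m\|f_0\|_m$. By Chebyshev's inequality,
\[
|\{f>\ell/2\}\cap\mathcal Q_2|\le C\ell^{-2}\jb{v_0}^{-2n}\le C\Theta^{-\beta_0-1}\le\frac CN\Theta^{-\beta_0}.
\]
For $N$ large, Theorem \ref{t:dg}(i) applies with $\Theta$ in place of $N$. It gives $f(t,x,v_0)\le\ell$, which is the desired inequality.
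\end{proof}

\section{Lower bounds}\label{s:lower}

In this section $f$ is a smooth solution on $[0,T_*)$, with $T_*<\infty$ and $f(0)\not\equiv0$.

\begin{lemma}[Strong maximum principle in velocity]\label{l:dich}
For $0<t<T_*$ and $x\in\T^3$, either $f(t,x,\cdot)\equiv0$, or $0<f(t,x,v)<1$ for all $v$.
\end{lemma}

\begin{proof}
Otherwise, the open set $\mathcal O=\{v:0<f<1\}$ is neither empty nor $\R^3$. So it contains an open ball $\mathcal B$ with a boundary point $v\notin\mathcal O$. The point $(t,x,v)$ is an interior extremum of $f$, and hence $Q(f)=\Tr f=0$ there.

Since $f(t,x,v)\in\{0,1\}$, the integrand $\Gamma$ does not change sign. Take $w$, not normal to $\partial\mathcal B$ at $v$, with $v+w\in\mathcal B$. There are arbitrarily small $h\perp w$ with $v+h\in\mathcal B$. For them $W>0$. By orthogonality also $v+h+w\in\mathcal B$, so $\Gamma\ne0$. These pairs $(h,w)$ form a set of positive measure. Thus $Q(f)\ne0$, a contradiction.
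\end{proof}

\begin{lemma}[Filling of vacuum]\label{l:fill}
There is a $t_1\in(0,T_*)$ such that $0<f(t_1)<1$ everywhere.
\end{lemma}

\begin{proof}
By continuity and Lemma \ref{l:dich}, there are $t_0\in(0,T_*)$, $x_0$ and $\eta>0$ such that $f(t_0,x,v)>0$ for $|x-x_0|\le\eta$ and all $v$. Fix $\bar\tau\le1$ with $0<\bar\tau<T_*-t_0$. For $v_1\in\R^3$, $x\in\R^3$ and $\tau=t-t_0\in[0,\bar\tau]$, let
\[
\varphi=\eta-A\tau-\big(\eta^2/4+|x-x_0-\tau v|^2+|v-v_1|^2\big)^{1/2}.
\]
Then $\Tr\varphi=-A$, and the first and second $v$ derivatives of $\varphi$ are bounded independently of $A$ and $v_1$. By \eqref{e:K0} and the smoothness of $f$ on $[t_0,t_0+\bar\tau]$, we can choose $A$, independent of $v_1$, with $|L_{\bar K}\varphi|<A$ and $|\Sigma f|\le A$.

The set $\{\varphi\ge0\}$ is compact. For $\ell>0$ small, the function $\psi=\ell e^{-A\tau}\varphi$ is strictly below $f$ at $\tau=0$. At a first contact point we would have
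\[
\Tr\psi\ge\Tr f\ge L_{\bar K}\psi-A\psi>\Tr\psi .
\]
So $f>\psi$ for all $\tau\in[0,\bar\tau]$. Let $\tau_1=\min(\bar\tau,\eta/(4A))$ and $t_1=t_0+\tau_1$. Then $f(t_1,x_0+\tau_1v_1,v_1)>0$ for every $v_1$. We conclude with Lemma \ref{l:dich}.
\end{proof}

\begin{prop}[Bounds up to the final time]\label{p:bounds}
There are positive constants $\delta$, $c_0$ and $C_m$ such that, for all $t\in[t_1,T_*)$,
\begin{equation}\label{e:standing}
f\le1-\delta,\qquad\|f(t)\|_m\le C_m\ \text{ for all }m,\qquad f\ge c_0\ \text{ in }\T^3\times B_4 .
\end{equation}
\end{prop}

\begin{proof}
We have $\sup f(t_1)<1$. The first two bounds follow from Lemma \ref{l:sat} and Theorem \ref{t:decay}.

Let $N=\max(2,C_4)$ and $\tau=\min(1,cN^{-\beta_0}/|B_2|)$, with $c$ given by Theorem \ref{t:dg} for $T=1$. On intervals of length at most $\tau$, the measure condition in part (ii) holds automatically. So if $f(t)\ge\ell$ in $\T^3\times B_V$, then $f\ge\ell/2$ in $\T^3\times B_{V-2}$ at all times in $[t,t+\tau]\cap[t_1,T_*)$. The step $\tau$ does not depend on $\ell$ or $V$. We start at $t_1$, with $V=4+2\lceil T_*/\tau\rceil$ and $\ell=\inf_{\T^3\times B_V}f(t_1)>0$, and iterate.
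\end{proof}

\section{Regularity estimates}\label{s:reg}

In this section $f$ is a smooth solution on $[0,T_*)$, with $T_*<\infty$, which satisfies \eqref{e:standing} for all $t\in[0,T_*)$. Let $\tau_0=\min(1,T_*/2)$. We fix $T<T_*$, and every norm includes a supremum over $t\in[0,T]$. Constants may depend on $T_*$, on those in \eqref{e:standing}, and on the restriction of $f$ to $[0,\tau_0]$. They do not depend on $T$.

By \eqref{e:standing}, $Pf(v,h)\lesssim\jb{v\cdot e}^{-5}$ and $Pf(v',h)\lesssim\jb h^5\jb{v\cdot e}^{-5}$. Also, $Pf(v,h)\ge c_0$ if $|v\cdot e|\le3$. Since $\kappa_1/\kappa\to0$ as $h\to0$, Lemma \ref{l:size} shows that both $k=\Ks$ and $k=K_0$ satisfy, for some $h_0>0$,
\begin{equation}\label{e:ellip}
k\lesssim|h|^{-3-2s}\jb{v\cdot e}^{-5},\qquad k\gtrsim|h|^{-3-2s}\ \text{ if } |h|\le h_0\text{ and }|v\cdot e|\le3 .
\end{equation}

\subsection{The H\"older estimate}

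By \eqref{e:nondiv}, the equation can be written as
\begin{equation}\label{e:sym}
\Tr f=L_{\Ks}f+H,\qquad H=f(1-f)\Sigma f+\big(\tfrac12-f\big)\int J(f'-f)\dd h .
\end{equation}

\begin{lemma}[Oscillation below a given scale]\label{l:holder}
There is an $\alpha_1>0$, independent of $T$, with the following property. If $0<\tau\le\tau_0$ and $\tau\|H\|_0\le1$, then
\[
\|\delta_yf\|_4\lesssim\min(1,|y|_*/r_\tau)^{\alpha_1}\qquad\text{for }|y|_*\le1 .
\]
\end{lemma}

\begin{proof}
The estimate is clear at times $t_0\le\tau_0$, and also when $|y|_*\ge r_\tau$. For $t_0\in[\tau_0,T]$ and any $z_0=(x_0,v_0)$, let
\[
u(t,x,v)=f\big(t_0+\tau t,\ x_0+\tau tv_0+\tau\tilde r_\tau M^{-1}x,\ v_0+\tilde r_\tau M^{-1}v\big).
\]
It solves $\Tr u=L_ku+\tau H$ for $t\in(-1,0]$. The new kernel is symmetric. Its value at the jump $\tilde h$ is $\tilde r_\tau^{3+2s}\Ks$, evaluated at the jump $h=\tilde r_\tau M^{-1}\tilde h$. Velocities in $B_2$ correspond to velocities in $B_2(v_0)$. By \eqref{e:M} and \eqref{e:ellip}, $k$ satisfies the hypotheses of Theorem \ref{t:IS}, with $\Lambda$ independent of $t_0$, $z_0$ and $\tau$. Since $0\le u\le1$, we get for $|y|_*\le r_\tau$,
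\[
|\delta_yf(t_0,z_0)|\lesssim\big(\jb{v_0}^q|y|_*/r_\tau\big)^{\alpha_0}.
\]
We also have $|\delta_yf|\lesssim\jb{v_0}^{-8-q}$. The geometric mean of these bounds gives the lemma with $\alpha_1=\alpha_0/2$.
\end{proof}

\subsection{Regularity above the order of the equation}

We now use the decomposition \eqref{e:K0}:
\begin{equation}\label{e:even}
\Tr f=\frac12\int K_0\,\delta_h^2f\dd h+\int K_1\,\delta_hf\dd h+f(1-f)\Sigma f .
\end{equation}
Given $(t_0,z_0)$, we apply Proposition \ref{p:schauder} with the frozen kernel $k(t,h)=K_0(t,z(t),h)$. It is admissible by \eqref{e:ellip}.

\begin{prop}[First gain of regularity]\label{p:base}
There is a $\mu\in(2s,2)\setminus\{1\}$, independent of $T$, such that $|f|_\mu\lesssim1$.
\end{prop}

\begin{proof}
Fix $a\in(s,\min(2s,1))$, and then $\epsilon\in(0,s)$ with $a(1-\epsilon)>s$. Note that $\epsilon<1/2$. Fix $\alpha\in(0,\epsilon\alpha_1]$ with $\alpha<\min(2s,2-2s)$. Finally, take $\mu\ne1$ with
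\begin{equation}\label{e:mu}
2s<\mu<2s+\frac{\alpha\epsilon}{2s}.
\end{equation}
Define $\ell\in(0,1]$ by $\ell^{-\mu}=1+|f|_\mu$. We have to bound $\ell$ from below.

We have $\|\delta_y^2f\|_4\lesssim\min(1,|y|_*/\ell)^\mu$, so $|f|_a\lesssim\ell^{-a}$. Let $\omega(r)=\min(1,r/\ell)^a$. By \eqref{e:marchaud},
\begin{equation}\label{e:omega}
|f'-f|+\int_{w\perp h}|f'_*-f_*|\dd w\lesssim\omega(|h|).
\end{equation}
Together with Lemma \ref{l:radon}, this gives
\[
\int_{\Sp}|\Jd|\dd e\lesssim\kappa(r)\min(r^{1/2},\omega(r))\le\kappa(r)\,r^\epsilon\omega(r)^{1-2\epsilon}.
\]
Since $\Jx$ is integrable and $\Sigma f$ is bounded,
\[
\|H\|_0\lesssim1+\int_0^\infty r^{\epsilon-1-2s}\omega(r)^{2-2\epsilon}\dd r\lesssim\ell^{\epsilon-2s}.
\]
So Lemma \ref{l:holder} applies with $\tau=c\,\ell^{2s-\epsilon}$. The radius $r_\tau$ is a constant multiple of $\ell^{1-\epsilon/2s}$, which is much larger than $\ell$ when $\ell$ is small.

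Let $\chi=\min(1,|y|_*/r_\tau)^{\alpha_1}$. From Lemma \ref{l:holder}, \eqref{e:K0} and \eqref{e:lin}, we get for all $y$,
\[
|\delta_yK_0|+|\delta_y(K_1\delta_hf)|\lesssim\kappa(h)\chi,\qquad|\delta_y(f(1-f)\Sigma f)|\lesssim\chi .
\]
By \eqref{e:omega}, we also have $|K_1\delta_hf|\lesssim\kappa\,\omega^2$. Hence
\[
\int|\delta_y(K_1\delta_hf)|\dd h\lesssim\chi^\epsilon\int\kappa\,\omega^{2-2\epsilon}\dd h\lesssim\chi^\epsilon\ell^{-2s}.
\]
The freezing error $\frac12\int(K_0-k)\delta_h^2f\dd h$ vanishes at $z(t)$. At $z(t)+y$ it is at most $C\chi\ell^{-\mu}$, because $\mu>2s$. Thus Proposition \ref{p:schauder} applies with $A=C\ell^{-\mu}r_\tau^{-\alpha}$, and
\[
|\delta_y^2f|\lesssim\jb v^{2q}\,\ell^{-(\mu+\alpha-\alpha\epsilon/2s)}|y|_*^{2s+\alpha}\qquad\text{for }|y|_*\le1 .
\]
We take the geometric mean of this bound, with weight $\mu/(2s+\alpha)<1$, and of $|\delta^2_yf|\lesssim\jb v^{-m}$ with $m$ large. We obtain
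\[
\ell^{-\mu}\lesssim\ell^{-\theta\mu},\qquad\theta=\frac{\mu+\alpha-\alpha\epsilon/2s}{2s+\alpha}.
\]
By \eqref{e:mu}, $\theta<1$. Therefore $\ell\gtrsim1$.
\end{proof}

\subsection{Estimates for derivatives}

\begin{prop}[Two derivatives]\label{p:deriv}
For every $m$, we have $\|f\|_{2,m}\lesssim1$.
\end{prop}

\begin{proof}
We show by induction, for $n=0,1,2$, that there is a $\mu_n\in(2s,2)\setminus\{1\}$ with
\[
|\partial^{\mathsf a}f|_{\mu_n}+\|\partial^{\mathsf a}f\|_m\lesssim1\qquad\text{for }|\mathsf a|=n\text{ and all }m .
\]
The case $n=0$ is Proposition \ref{p:base}. Let $\bar\mu=\min(\mu_0,1)$. We fix $\beta\in(0,\min(2s,1))$ with $\beta+\bar\mu>2s$, and set $\mu_*=\min(\mu_0,\beta+\bar\mu)>2s$. We then fix $\epsilon>0$ so small that $(1-\epsilon)\mu_*>2s$ and $\alpha:=\epsilon\beta<2-2s$. For $n=1,2$, we choose $\mu_n\in(2s,2s+\alpha)\setminus\{1\}$.

Let $n\in\{1,2\}$ and $Y=1+\max_{|\mathsf a|=n}|\partial^{\mathsf a}f|_{\mu_n}$. By \eqref{e:marchaud}, every derivative $u$ of $f$ of order $n$ satisfies $\|\delta_yu\|_4\lesssim Y|y|_*^\beta$ for $|y|_*\le1$. Lower order derivatives satisfy the same bound without the factor $Y$. We differentiate \eqref{e:even}, with $h$ and $w$ fixed. For $g=\partial^{\mathsf a}f$ with $|\mathsf a|=n$,
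\[
\Tr g=L_{K_0}g+\int I_h\dd h+I_0,
\]
where
\[
I_h=\partial^{\mathsf a}\big(\tfrac12K_0\delta_h^2f+K_1\delta_hf\big)-\tfrac12K_0\delta_h^2g,\qquad
I_0=\partial^{\mathsf a}\big(f(1-f)\Sigma f\big)-[\partial^{\mathsf a},v\cdot\nabla_x]f .
\]
After expanding, each term has at most one factor of order $n$. Each integral over a plane has a factor that decays like the power $-4$. Therefore, for all $y$,
\begin{equation}\label{e:I1}
|\delta_yI_h|\lesssim Y\kappa(h)\min(1,|y|_*)^\beta,\qquad|\delta_yI_0|\lesssim Y\min(1,|y|_*)^\beta .
\end{equation}

We claim that also
\begin{equation}\label{e:I2}
|I_h|\lesssim Y\kappa(h)\min(1,|h|)^{\mu_*}.
\end{equation}
It is enough to consider $|h|\le1$. The term $\partial^{\mathsf a}K_0\,\delta_h^2f$ is at most $CY\kappa|h|^{\mu_0}$. If $n=2$, the terms $\partial K_0\,\delta_h^2\partial f$ are at most $CY\kappa|h|^{1+\beta}$. The integrand of $K_1\delta_hf$ contains the two differences $f'_*-f_*$ and $f'-f$. If one of them receives no derivative, it gives a factor $|h|^{\bar\mu}$, and the rest of the term gives $Y|h|^\beta$. Otherwise $n=2$ and each receives one derivative. We then bound one by $CY|h|$ and the other by $C|h|^\beta$. This proves \eqref{e:I2}.

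The geometric mean of \eqref{e:I1} and \eqref{e:I2}, with weights $\epsilon$ and $1-\epsilon$, gives $\int|\delta_yI_h|\dd h\lesssim Y|y|_*^\alpha$. The freezing error $L_{K_0}g-L_kg$ vanishes at $z(t)$ and is at most $CY\min(1,|y|_*)^\beta$ at $z(t)+y$. By Proposition \ref{p:schauder},
\begin{equation}\label{e:I3}
|\delta_y^2g|\lesssim Y\jb v^{2q}|y|_*^{2s+\alpha}\qquad\text{for }|y|_*\le1 .
\end{equation}

Write $g=\partial_iu$, where $u$ is a derivative of order $n-1$, and let $\mathbf e_i\in\R^6$ be the corresponding unit vector. For $0<\eta\le1$,
\[
g(z)=\frac{u(z+\eta\mathbf e_i)-u(z-\eta\mathbf e_i)}{2\eta}-\frac1{2\eta}\int_0^\eta\delta^2_{\theta\mathbf e_i}g(z)\dd\theta .
\]
Thus $|g|\lesssim\eta^{-1}\jb v^{-m_2}+Y\jb v^{2q}\eta^{1/q}$ for any $m_2$. We take $\eta=Y^{-1/2}\jb v^{-m_1}$, with $m_1$ and then $m_2$ large. This gives
\begin{equation}\label{e:I4}
\|g\|_m\lesssim Y^{1-1/(2q)}\qquad\text{for every }m .
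\end{equation}
Finally, we take the geometric mean of \eqref{e:I3}, with weight $\mu_n/(2s+\alpha)<1$, and \eqref{e:I4}. We get $Y\lesssim Y^\theta$ for some $\theta<1$. So $Y\lesssim1$, and \eqref{e:I4} completes the induction.
\end{proof}

\section{Proof of the main result}\label{s:proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
By Proposition \ref{p:local}, there is a unique maximal smooth solution, defined on some interval $[0,T_*)$. If $T_*<\infty$, then $\|f(t)\|_{2,4}\to\infty$ as $t\to T_*$.

Suppose that $T_*<\infty$. Then $f_0\not\equiv0$, and Proposition \ref{p:bounds} gives \eqref{e:standing} on an interval $[t_1,T_*)$. We move the origin of time to $t_1$ and apply Proposition \ref{p:deriv}. It shows that $\|f(t)\|_{2,4}$ stays bounded, a contradiction.

Smoothness in time follows by differentiating the equation, since $Q$ is a continuous polynomial map from $\Sch$ to itself.
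\end{proof}

\appendix

\section{Short time existence}\label{s:local}

\begin{prop}[Local solutions]\label{p:local}
Let $f_0\in\Sch$ with $0\le f_0\le1$. There is a smooth solution on $[0,T]$ with $f(0)=f_0$, where $T>0$ depends only on $\phi$ and on an upper bound for $\|f_0\|_{2,4}$. Two smooth solutions with the same initial datum coincide.
\end{prop}

\begin{proof}
We write $C(\cdot)$ for a constant that is a nondecreasing function of its argument.

\medskip\noindent\emph{Step 1: approximate solutions.}
Let $\chi_\eps(h)=\min(1,|h|/\eps)^2$. We define $Q^\eps$ by replacing $W$ with $\chi_\eps W$ in \eqref{e:carleman}. The function $\kappa_\eps=\chi_\eps\kappa$ is integrable. Each monomial of $\Gamma$ contains one of $f,f'$ and one of $f_*,f'_*$. It follows that $Q^\eps$ is a bounded polynomial map for each norm $\|\cdot\|_{n,m}$ with $m\ge4$, and
\[
\|Q^\eps(f)\|_{n,m}\le C_\eps\big(\|f\|_4+\|f\|_{n-1,m}\big)\,(1+\|f\|_{n,m}).
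\]
The term $\|f\|_{n-1,m}$ is absent when $n=0$. Picard iteration along characteristics gives a solution with values in $\Sch$, which exists as long as $\|f\|_4$ is bounded.

This solution takes values in $[0,1]$, by the argument of \cite{Dol}. Indeed, replace $f$ by $\min(f_+,1)$ inside $Q^\eps$. The new right hand side is nonnegative where $f\le0$ and nonpositive where $f\ge1$. So the solution of the modified problem stays in $[0,1]$, and it equals $f$ by uniqueness.

In the next two steps, $\bar K$, $J$ and $\Sigma$ include the radial factor $\chi_\eps$. The bounds \eqref{e:lin} hold uniformly in $\eps$.

\medskip\noindent\emph{Step 2: derivatives of the kernel.}
We say that a signed kernel $k$ has size at most $A$ if $|k|\le A\kappa$ and $|PV\int hk\dd h|\le A$. By Taylor's formula, we then have
\begin{equation}\label{e:sizeL}
\|L_ku\|_m\lesssim A\|u\|_{2,m}.
\end{equation}
For $j=|\mathsf b|$, we claim that $\partial^{\mathsf b}\bar K$ has size at most $C(\|f\|_{2,4})$ if $j\le2$, and at most $C(\|f\|_{j-1,4})(1+\|f\|_{j,4})$ if $j\ge3$.

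The pointwise bound is clear from \eqref{e:Pi}. As for the first moment, a term whose starred factors are all evaluated at $v'_*$ is even in $h$. If they are all evaluated at $v_*$, the first moment is bounded by \eqref{e:lin}. In a term $\partial^{\mathsf b_1}f(v'_*)\,\partial^{\mathsf b_2}f(v_*)$, we move the factor with fewer derivatives to the other point. The error is $O(|h|\kappa)$, and it costs one more derivative on that factor. This proves the claim.

Together with \eqref{e:nondiv}, it shows that $Q^\eps$ and $Q$ are bounded polynomial maps from $\|\cdot\|_{n+2,m}$ to $\|\cdot\|_{n,m}$, uniformly in $\eps$.

\medskip\noindent\emph{Step 3: uniform estimates.}
Let $n\ge2$, $m\ge4$, and
\[
U=\sum_{|\mathsf a|\le n}|\partial^{\mathsf a}f|^2,\qquad
\mathcal G=\sum_{|\mathsf a|\le n}\int\bar K|\delta_h\partial^{\mathsf a}f|^2\dd h,\qquad
\mathcal N=\jb v^{-m}(1+\|f\|_{n,m}).
\]
In this step, constants depend on $\|f\|_{2,4}$ if $n=2$, and on $\|f\|_{n-1,m}$ if $n\ge3$. We claim that for $|\mathsf a|\le n$,
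\begin{equation}\label{e:bern}
|\Tr\partial^{\mathsf a}f-L_{\bar K}\partial^{\mathsf a}f|\lesssim\mathcal N+\mathcal G^{1/2}.
\end{equation}
We differentiate \eqref{e:nondiv}. By Step 2 and \eqref{e:lin}, all the resulting terms are at most $C\mathcal N$, except those of the form $L_{\partial\bar K}u$, where $u$ is a derivative of order at most $n-1$.

To treat them, let $\bar k(h)=\int_{w\perp h}\Pi\dd w$. By \eqref{e:exch}, $\bar K-\kappa_\eps\bar k$ and its first derivatives in $z$ are $O(\kappa_1)$. Using the first moment bound for $\partial\bar K$, we find
\[
|L_{\partial\bar K}u|\lesssim\mathcal N+\int_0^1\int_{B_\lambda}\kappa_\eps(h)\,|\partial\bar k(h)|\,|h|\,|\delta_{\theta h}\nabla_vu|\dd h\dd\theta .
\]
For fixed $e$, the function $(z,r)\mapsto\bar k(re)$ is defined for all $r\in\R$. It is nonnegative and has bounded second derivatives, so its square root is Lipschitz. Hence
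\[
|\partial\bar k(h)|\lesssim\bar k(h)^{1/2}\lesssim\bar k(\theta h)^{1/2}+|h| .
\]
The term $|h|$ contributes at most $C\mathcal N$. For the other one we use that $\kappa_\eps(h)\lesssim\theta^{1+2s}\kappa_\eps(\theta h)$ in $B_\lambda$. By the Cauchy--Schwarz inequality and a dilation in $h$, it contributes at most
\[
C\int_0^1\theta^{s-1}\dd\theta\,\Big(\int_{B_\lambda}\kappa_\eps\bar k\,|\delta_h\nabla_vu|^2\dd h\Big)^{1/2}\lesssim\mathcal G^{1/2}+\mathcal N .
\]
This proves \eqref{e:bern}.

Since $L_{\bar K}(g^2)=2gL_{\bar K}g+\int\bar K|\delta_hg|^2\dd h$, we deduce
\[
\Tr U\le L_{\bar K}U-\mathcal G+C\mathcal N(\mathcal N+\mathcal G^{1/2})\le L_{\bar K}U+C\mathcal N^2 .
\]
At a maximum point of $\jb v^{2m}U$, we have $L_{\bar K}U\le\|U\|_{2m}L_{\bar K}\jb v^{-2m}\lesssim\mathcal N^2$, by \eqref{e:sizeL}. Therefore
\[
\frac{\mathrm d}{\mathrm dt}\|U\|_{2m}\lesssim1+\|U\|_{2m}.
\]
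For $(n,m)=(2,4)$, this bounds $\|f\|_{2,4}$ on an interval $[0,T]$ as in the statement. By induction on $n$, every norm $\|f\|_{n,m}$ is bounded on the same interval, uniformly in $\eps$. The time derivatives are bounded by Step 2. Moreover $Q^\eps\to Q$ uniformly on bounded subsets of $\Sch$, because the spherical averages of the integrand in \eqref{e:ide} are $O(|h|^2\kappa)$. By the Arzel\`a--Ascoli theorem, a subsequence converges to a smooth solution.

\medskip\noindent\emph{Step 4: uniqueness.}
Let $f$ and $\tilde f$ be two smooth solutions on a compact interval, and let $g=f-\tilde f$. The difference of their kernels $\bar K$ has size at most $C\|g\|_4$. This follows as in Step 2, always moving the factor that is not $g$. By \eqref{e:nondiv}, \eqref{e:lin} and \eqref{e:sizeL},
\[
\|\Tr g-L_{\bar K}g\|_4\le C\|g\|_4 .
\]
Evaluating at a maximum point of $\pm\jb v^4g$, we get $\frac{\mathrm d}{\mathrm dt}\|g\|_4\le C\|g\|_4$. Thus $g\equiv0$ if $g(0)=0$.
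\end{proof}

\end{document}
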